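\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thmin}{Theorem}
\renewcommand{\thethmin}{\Alph{thmin}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\D{\mathbb D}
\def\Sp{\mathbb S}
\def\SS{\mathcal S}
\def\RR{\mathcal R}
\def\eps{\varepsilon}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\Int}{Int}

\begin{document}
\title{On the rank of the spheres of dimension $8j+3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The rank of a closed manifold, in the sense of Milnor, is the largest number of commuting vector fields on it that are independent at every point. Lima showed in the 60's that the $3$-sphere has rank $1$, although it carries three independent vector fields. We prove that, for every large $j$, the sphere of dimension $8j+3$ has rank exactly $3$. Together with Adams' theorem, this determines the rank of $\Sp^n$ for all large $n$ not congruent to $7$ modulo $8$.
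\end{abstract}

\tableofcontents
\bigskip

This article deals with commuting vector fields on spheres. Manifolds, maps and vector fields are $C^\infty$. Milnor defined the \emph{rank} of a closed manifold $M$ as the largest $k$ such that $M$ carries $k$ commuting vector fields which are linearly independent at each point, that is, a locally free action of $\R^k$ (see \cite{TW} for the questions he raised in 1963). If the fields are not required to commute, the corresponding number is the \emph{span} of $M$. Thus $\rk M\le\spn M$.

The span of spheres was computed by Adams \cite{Ad}: if $n+1$ is an odd multiple of $2^{4c+d}$, with $0\le d\le3$, then $\spn\Sp^n=8c+2^d-1$. So the rank of $\Sp^n$ is $0$ when $n$ is even and $1$ when $n\equiv1\pmod 4$. The first case in which commutation matters is $n\equiv3\pmod8$, where the span is $3$. For $n=3$, Lima \cite{Li} proved that the rank is only $1$. Later work classified the manifolds whose rank is one less than their dimension \cite{RRW,CR}, related the rank to Pontryagin classes \cite{Tu}, and showed that it is not additive under products \cite{TW}. None of this decides the case of the spheres $\Sp^{8j+3}$ with $j\ge1$. We show that, in high dimension, commutation costs nothing there.

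\begin{thmin}\label{t:main}
There is an integer $n_0$ such that every sphere $\Sp^n$ with $n\ge n_0$ and $n\equiv3\pmod4$ carries a smooth locally free action of $\R^3$. In particular,
$$\rk\Sp^n=3\qquad\text{for all } n\ge n_0 \text{ with } n\equiv3\pmod8 .$$
\end{thmin}

Hence rank and span agree for all large spheres, except possibly in dimensions $n\equiv7\pmod8$. In those dimensions we only obtain a lower bound, to be compared with the inequality $\spn\Sp^n\le2v+1$, valid when $n+1$ is an odd multiple of $2^v$.

\begin{thmin}\label{t:higher}
Let $v\ge2$. If $2^v$ divides $n+1$ and $n$ is large enough in terms of $v$, then $\rk\Sp^n\ge v+1$.
\end{thmin}

We do not determine the rank for $n\equiv7\pmod8$. We have not computed $n_0$ either, and our proof says nothing about $\Sp^{11}$.

\subsection*{Filling holes}

The pattern of the proof resembles Thurston's construction of foliations on $3$-manifolds \cite{Th}, in the form used by Eynard-Bontemps \cite{EB} after Schweitzer \cite{Sc2} and Larcanch\'e \cite{La}. One first solves the problem outside some holes. A hole which cannot be filled is traded for a hole of another shape. By a theorem of Herman \cite{He}, the holonomy around the new hole is a product of two factors, each of them conjugate to a rotation. Each factor is then led to a Reeb component of its own, which absorbs it. The Siphon Lemma of \cite{EB} exploits the resulting freedom to send holonomy wherever it can be absorbed.

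Our construction for actions is analogous. The holonomy is replaced by a function, the curvature of a circle bundle along the orbits. Herman's decomposition is replaced by the identity $J=K-K\circ g$, where $K$ is invariant under a torus action and $g$ is a diffeomorphism. The two Reeb components are replaced by two sectors of a planar orbit, in which this orbit spirals towards the orbits of two conjugate torus actions.

\subsection*{Outline of the proof of Theorem \ref{t:main}}

\emph{Step 1}. By cutting and pasting, we produce spheres $\Sp^{N-1}$ of large rank, for $N$ divisible by a large power of $2$ (see the appendix). On $\Sp^{N+3}=(\D^4\times\Sp^{N-1})\cup(\Sp^3\times\D^N)$, this gives an action outside the hole $\Sp^3\times\D^N$. Cutting and pasting alone gives three vector fields only when $8$ divides $n+1$.\medskip

\emph{Step 2}. We trade this hole for $P\times\D^N$, where $P$ is the Heisenberg manifold, a circle bundle over $\T^2$. To do so, we replace $\D^4$ by a parallelizable $4$-manifold of Euler characteristic $1$ bounded by $P$. The ambient manifold is then no longer a sphere, but it can be turned back into one by surgeries that respect the action (Section \ref{s:surgery}).\medskip

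\emph{Step 3}. We fill the new hole (Section \ref{s:filling}). This is the main step. It amounts to finding an action of $\R^2$ on $\T^2\times\D^N$ along whose orbits the area form of $\T^2$ is exact. The three steps are put together in Section \ref{s:proof}.\medskip

Several tools are borrowed from elsewhere. The trap of Section \ref{ss:trap} is a plug of the kind introduced by Wilson \cite{Wi} and Schweitzer \cite{Sc1}. Our handles generalize Asimov's round handles \cite{As}. The gluing of local torus actions is in the spirit of Cheeger--Gromov \cite{CG} and Paternain--Petean \cite{PP}. Joins were used for vector fields by James \cite{Ja}. The role of Heisenberg manifolds in framed bordism, which suggested Step 2, is due to Deninger and Singhof \cite{DS}.\medskip

\noindent\textbf{Conventions}. A \emph{$k$-action} on a manifold is a $k$-tuple of commuting vector fields which are independent at each point. On an open manifold, they need not be complete. We will constantly use the following fact: if some fields $Z_i$ commute, and if the functions $a_{\alpha i}$ are constant along all of them, then the fields $\sum_ia_{\alpha i}Z_i$ commute. A vector field on $\Sp^{N-1}$ is always extended to $\R^N\setminus\{0\}$ so as to be invariant under dilations.

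\section{From the torus to the Heisenberg manifold}\label{s:filling}

In this section we fix an even integer $N\ge4$ and a nonsingular vector field $Z_0$ on $\Sp^{N-1}$. Let $V=(\R/12\Z)\times\R^N$, with coordinates $(y,z)$. Put $\rho=|z|$ and $V^\circ=\{\rho<1\}$. Given an object on $V$, a subscript $a\in\{1,2\}$ denotes its copy on the $a$-th factor of $V\times V$.

\begin{proposition}\label{p:exact}
There exist a nonsingular vector field $\xi$ on $V$, a $1$-form $\alpha$ on $\R/12\Z$ with integral $1$, a $2$-action $(X_1,X_2)$ on $V\times V$ and two functions $\beta_1,\beta_2$ on $V\times V$ such that:
\begin{itemize}
\item $\xi=Z_0$ outside a compact subset of $V^\circ$;
\item $X_a=\xi_a$ and $\beta_a=0$ outside a compact subset of $V^\circ\times V^\circ$;
\item $(\alpha_1\wedge\alpha_2)(X_1,X_2)=X_1\beta_2-X_2\beta_1$.
\end{itemize}
\end{proposition}

\begin{corollary}[Filling Lemma]\label{c:filling}
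Let $P$ be a principal circle bundle over $\T^2$. There is a $3$-action $(Y_1,Y_2,Y_3)$ on $P\times\R^N\times\R^N$ with the following property. For $a=1,2$, on the set $\{|z_a|\ge1\}$, the $z_a$-component of each $Y_i$ is a constant multiple of $Z_0$, and its other components do not depend on $z_a$.
\end{corollary}

\begin{proof}
Let $Y_3$ generate the circle action. For some constant $e$, the bundle $P$ has a connection with curvature $e\,\alpha_1\wedge\alpha_2$. Pull it back to $V\times V$. The horizontal lifts of $X_1,X_2$ satisfy
$$[X_1^h,X_2^h]=-e\,(\alpha_1\wedge\alpha_2)(X_1,X_2)\,Y_3 .$$
So the fields $Y_a=X_a^h+e\beta_aY_3$ commute with each other and with $Y_3$. The three fields are independent. On $\{|z_1|\ge1\}$ we have $Y_1=Z_0(z_1)$ and $Y_2=\xi_2^h$, and symmetrically on $\{|z_2|\ge1\}$.
\end{proof}

The rest of the section proves Proposition \ref{p:exact}. We start from the product action $(\xi_1,\xi_2)$ and modify it near a corner of a family of planar orbits.

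\subsection{A flow with a trap}\label{ss:trap}

Choose a function $\lambda(y,\rho)$ with values in $[0,1]$ such that:
\begin{itemize}
\item $\lambda=1$ for $\rho\le1/8$ and on $[-3,4]\times\{\rho\le3/4\}$;
\item $\lambda=0$ for $\rho\ge7/8$ and on $[5,6]\times\{\rho\ge1/4\}$.
\end{itemize}
The field $\xi^0=\lambda\partial_y+(1-\lambda)Z_0$ is nonsingular. Let $b,\bar b$ be functions of $y$ with integral $1$, supported in $(3,4)$ and $(5,6)$ respectively. Let $J$ be a function of $\rho$, equal to $1$ for $\rho\le1/4$ and to $0$ for $\rho\ge1/2$. Set
$$\alpha=\bar b\,dy,\qquad h=J\int_{-3}^y(\bar b-b),\qquad\alpha'=\alpha-dh .$$
The function $h$ has compact support in $V^\circ$. The closed form $\alpha'$ vanishes on $[-3,3]\times\R^N$, and
$$\alpha'(\xi^0)=\lambda\big((1-J)\bar b+Jb\big)=bJ .$$

We now trap the backward orbits of the support of $bJ$. Let $\Omega=\T^3\times\R^{N-3}$, with points $\omega=(\theta,x)$. Let $R,S^1,S^2$ be the generators of the action of $\T^3$, and put $\Omega(r)=\T^3\times\{|x|<r\}$. Embed $\Omega$ as an open subset of the ball $\{\rho<3/4\}$. Composing with a compactly supported diffeomorphism of this ball, we arrange that $\Omega(1)$ contains $\{\rho\le1/2\}$. From now on, $J$ is regarded as a function on $\Omega$ with compact support in $\Omega(1)$.

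Let $\delta$ be a function on $(-1,4)$ which is zero on $(-1,0]$, positive on $(0,4)$, equal to $y^2e^{-1/y}$ on $(0,1]$ and equal to $1$ on $[2,4)$. Let $t$ be the primitive of $1/\delta$ on $(0,4)$ such that
$$t=-e^{1/y}\quad\text{on }(0,1].$$
Choose a function $G$ on $(0,4)$, equal to $t$ on $(0,1]$ and to $0$ on $[2,4)$. Put $\gamma=\delta G'=dG/dt$ on $(0,4)$ and $\gamma=1$ on $(-1,0]$. Extend $\delta\ge0$ and $\gamma$ to $[-3,4]$ so that they have no common zero and $(\delta,\gamma)=(1,0)$ near $-3$.

Let $\kappa(x)\in[0,1]$ have compact support and be equal to $1$ on $\Omega(5)$. Define
$$\xi=(1-\kappa)\,\partial_y+\kappa\,(\delta\,\partial_y+\gamma R)\quad\text{on }[-3,4]\times\Omega,$$
and $\xi=\xi^0$ elsewhere. This field is nonsingular, and it differs from $\xi^0$ only where $\alpha'=0$. Therefore
\begin{equation}\label{e:flux}
\alpha'(\xi)=bJ,\qquad\text{and}\qquad\xi=\delta\,\partial_y+\gamma R\ \text{ on }(-1,4)\times\Omega(5).
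\end{equation}

\subsection{Opening the corner}\label{ss:corner}

Let $Q=(-1,1)^2$, with coordinates $(y_1,y_2)$, and let $D_a=\delta(y_a)\partial_{y_a}$. On $Q\times\Omega(5)^2$ we have $\xi_a=D_a+R_a$. On the open quadrant $Q^+=(0,1)^2$, the functions $t_a=t(y_a)$ are coordinates in which $D_a=\partial/\partial t_a$. All half-lines along which $t_1$ and $t_2$ tend to $-\infty$ converge to the origin of $Q$. The next lemma separates them according to their slope.

\begin{lemma}\label{l:corner}
There exist:
\begin{itemize}
\item a smooth family $(D_1^s,D_2^s)$, $s\in[0,1]$, of commuting pairs of vector fields on $Q$, equal to $(D_1,D_2)$ for $s=0$ and outside a fixed compact subset of $Q$;
\item an embedding $H\colon Q^+\to Q$, equal to the identity outside this compact set, which carries $D_a$ to $D_a^1$;
\item a chart $\RR=(-\eta,\eta)\times(-1,1)$ in $Q$, with coordinates $(p,u)$, such that $\RR\cap H(Q^+)=\{p>0\}$.
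\end{itemize}
Moreover, $D^1_a=0$ on the part $\{p\le0\}$ of $\RR$. On the part $\{p>0\}$, the functions $t_a$, transported by $H$, satisfy $u=\log(t_2/t_1)$. The functions $1/t_a$ extend by zero to smooth functions on $\RR$.
\end{lemma}

\begin{proof}
Put $p=y_1+y_2$ and $q=y_1-y_2$. On $Q^+$, put
$$u=\log\frac{t_2}{t_1}=\frac1{y_2}-\frac1{y_1}=\frac{4q}{p^2-q^2}.$$
Let $\psi$ be an odd nondecreasing function with $\psi(u)=u$ for $|u|\le1$ and $\psi(u)=2$ for $u\ge3$. Let $\ell$ be the half-line $\{q=0,\ p\le0\}$. Define $\Psi$ on $Q\setminus\ell$ by $\Psi=\psi(u)$ on $Q^+$ and $\Psi=2\,\mathrm{sign}(q)$ elsewhere. This function is smooth and satisfies $\partial_q\Psi\ge0$. Each of its derivatives is bounded by a negative power of $|y|$, because $y_1/y_2$ is close to $1$ wherever $|y|$ is small and $|u|\le3$.

Let $\zeta\ge0$ have compact support in $Q$ and be equal to $1$ near the origin. For a small $\eps>0$, set
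$$H_s(p,q)=(p,\ q+s\eps\,\zeta\Psi).$$
The $q$-derivative of the second component is at least $1/2$. Hence $H_s$ is a diffeomorphism from $Q\setminus\ell$ onto the complement of
$$\Lambda_s=\{p\le0,\ |q|\le2s\eps\,\zeta(p,0)\}.$$
Define $D_a^s=(H_s)_*D_a$ outside $\Lambda_s$, and $D^s_a=0$ on $\Lambda_s$.

These fields are smooth in all variables, including $s$. Indeed, $D_a$ vanishes near $\ell\setminus\{0\}$ and is infinitely flat at the origin. On the other hand, every derivative of $H_s$ or $H_s^{-1}$, in space or in $s$, is bounded by a negative power of $|y|$, where $y$ is the point of the source. So all derivatives of $D^s_a$ tend to zero as one approaches $\Lambda_s$. The two fields clearly commute. Let $H$ be the restriction of $H_1$ to $Q^+$.

For $|u|\le1$ and $p$ near $0$, the equation $4q=u(p^2-q^2)$ has a smooth solution $q(p,u)=O(p^2)$. So for $\eta$ small, the map $(p,u)\mapsto(p,\,q(p,u)+\eps u)$ is a chart $\RR$. Its part $\{p\le0\}$ lies in $\Lambda_1$. On its part $\{p>0\}$, it is the map $H$ written in the coordinates $(p,u)$. Finally, $1/t_a=-e^{-1/y_a}$, where $y_a=\frac12(p\pm q(p,u))$ is a smooth function on $\RR$ equivalent to $p/2$. This proves the last assertion.
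\end{proof}

\subsection{Two siphons}\label{ss:siphons}

We first decompose $J$. Take a constant $C>\sup|\partial J/\partial x_1|$. Let $K$ be a function of $x$ alone, compactly supported in $\Omega(2)$ and equal to $Cx_1$ on $\Omega(1)$. The map
$$g(\theta,x)=\big(\theta,\ x-C^{-1}J(\theta,x)\,e_1\big)$$
is a diffeomorphism of $\Omega$ with support in $\Omega(1)$. The functions $K^1=K$ and $K^2=K\circ g$ satisfy
\begin{equation}\label{e:dec}
J=K^1-K^2 .
\end{equation}

Consider the following four $2$-actions on $\Omega\times\Omega$:
\begin{itemize}
\item $R=(R_1,R_2)$, with one field on each factor;
\item $\sigma=(\sigma_1,\sigma_2)$, which is $(S^1,S^2)$ acting on the second factor;
\item $\tau^1$, which is $(S^1,S^2)$ acting on the first factor;
\item $\tau^2$, which is $(g^{-1}_*S^1,g^{-1}_*S^2)$ acting on the first factor.
\end{itemize}
The action $\sigma$ commutes with each of the other three, and forms a $4$-action with it. The action $\tau^i$ preserves the function $K^i(\omega_1)J(\omega_2)$.

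For $i=1,2,3$, let $\bar c_i(x)\in[0,1]$ be compactly supported in $\Omega(6-i)$ and equal to $1$ near the closure of $\Omega(5-i)$. Put $c_i=\bar c_i(x(\omega_1))\,\bar c_i(x(\omega_2))$. These functions are invariant under the four actions.\medskip

\noindent\textbf{The new action}. On $Q\times\Omega(5)^2$, first replace $\xi_a$ by $D_a^{c_1}+R_a$. This is still a $2$-action, since $c_1$ is invariant and $R_1,R_2$ are independent.

We then make a second modification on $\RR\times\Omega(4)^2$, where $c_1=1$. Choose functions $B_0,B_1,B_2$ with compact support in $\RR$, independent of $p$ for $|p|$ small, such that:
\begin{itemize}
\item $B_1$ and $B_2$ have disjoint supports, near which $B_0=1$;
\item for $i=1,2$, $B_i=1$ near some point $(0,u_i)$.
\end{itemize}
Put
$$\phi_R=1-c_2B_0,\qquad\phi_\sigma=c_2B_0-c_3(B_1+B_2),\qquad\phi_i=c_3B_i\quad(i=1,2).$$
These four functions add up to $1$. To each of them, say $\phi$, we associate a $2\times2$ matrix $M(\phi)$ by
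$$M(\phi)_{ab}=\frac{\partial(\phi\,t_b)}{\partial t_a}\quad\text{for }p>0,$$
$$M(\phi)=\phi\,I+\partial_u\phi\begin{pmatrix}-1&-e^{u}\\ e^{-u}&1\end{pmatrix}\quad\text{for }p\le0 .$$
For small $p>0$, the function $\phi$ does not depend on $p$ and $u=\log(t_2/t_1)$, so the two formulas agree. Hence $M(\phi)$ is smooth. The last matrix above is nilpotent, so
\begin{equation}\label{e:det}
\det M(\phi)=\phi^2\quad\text{for }p\le0 .
\end{equation}
Define
$$X_a=D_a^1+\sum_{b=1}^2\Big(M(\phi_R)_{ab}\,R_b+M(\phi_\sigma)_{ab}\,\sigma_b+M(\phi_1)_{ab}\,\tau^1_b+M(\phi_2)_{ab}\,\tau^2_b\Big).$$
Outside the support of $c_2B_0$, this is $D^1_a+R_a$. So we obtain vector fields $X_1,X_2$ on $V\times V$, equal to $\xi_1,\xi_2$ outside a compact subset of $Q\times\Omega(5)^2$.

Let us check that they form a $2$-action. Near any point, the formula involves only $\sigma$ and one of the three other actions. These commute, and they preserve the coefficients. For $p>0$, we have $D_a^1=\partial/\partial t_a$ and the columns of each $M(\phi)$ are gradients. For $p\le0$, we have $D^1_a=0$. In both cases $[X_1,X_2]=0$. For $p>0$, independence follows from that of $D_1^1,D_2^1$. For $p\le0$, it follows from \eqref{e:det}, since one of the four functions $\phi$ is nonzero.\medskip

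\noindent\textbf{Absorbing the curvature}. The modifications took place where $\alpha'_1$ and $\alpha'_2$ vanish. So by \eqref{e:flux},
\begin{equation}\label{e:curv}
(\alpha'_1\wedge\alpha'_2)(X_1,X_2)=b(y_1)\,b(y_2)\,J(\omega_1)\,J(\omega_2).
\end{equation}
Extend $H$ by the identity to $(0,4)^2$ and let $U$ be its image. The functions $t_1,t_2$, transported by $H$, identify $U$ with an open quadrant of the plane. On $U\times\Omega(2)^2$ we have $X_a=\partial_{t_a}+\partial_{t_a}\Theta_t$, where $\Theta_t$ is the vector field on $\Omega(2)^2$ given by
$$\Theta_t=\sum_{b}t_b\,(\phi_RR_b+\phi_\sigma\sigma_b+\phi_1\tau^1_b+\phi_2\tau^2_b)\quad\text{over }\RR,$$
and by $\Theta_t=G_1R_1+G_2R_2$ elsewhere, $G_a$ being $G$ regarded as a function of $t_a$. Let $\Phi_t$ be the time-one map of $\Theta_t$. Locally in $t$, the field $\Theta_t$ stays in a fixed abelian Lie algebra. Hence the diffeomorphism $(t,\omega)\mapsto(t,\Phi_t(\omega))$ carries $\partial_{t_a}$ to $X_a$.

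We use this diffeomorphism as a chart. On the support of \eqref{e:curv} we have $\Phi_t=\mathrm{id}$. So in this chart, the function \eqref{e:curv} reads $\tilde b(t)J(\omega_1)J(\omega_2)$, with $\tilde b$ compactly supported in $U$.

For $i=1,2$, choose a bump function $k_i(u)$ supported very near $u_i$, and a function $e(p)$ equal to $1$ near $0$ and supported very near $0$. We can arrange that $B_i=1$ near the support of $e\,k_i$. The differential of the $1$-form $e(p)k_i(u)\,du$ has compact support in $U$ and nonzero integral. Multiplying this form by a constant and adding a compactly supported form, we get a $1$-form $\mu^i$ on $U$ such that
$$d\mu^i=\tilde b\,dt_1\wedge dt_2 .$$
In the chart, define
$$\beta'_a=\Big(K^1(\omega_1)\,\mu^1(\partial_{t_a})-K^2(\omega_1)\,\mu^2(\partial_{t_a})\Big)J(\omega_2).$$
By \eqref{e:dec}, the function $X_1\beta'_2-X_2\beta'_1$ is equal to \eqref{e:curv}.

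We claim that $\beta'_a$ extends by zero to a smooth function on $V\times V$. This needs checking only at the end $p\to0$ of the support of $\mu^i$. There $\Phi_t$ belongs to the flow of $\tau^i$, which preserves $K^i(\omega_1)J(\omega_2)$. So in the original coordinates, $\beta'_a$ is a constant multiple of
$$K^i(\omega_1)\,J(\omega_2)\,k_i(u)\,\frac{\partial u}{\partial t_a}=\pm\,K^i(\omega_1)\,J(\omega_2)\,\frac{k_i(u)}{t_a}.$$
This extends smoothly by Lemma \ref{l:corner}. The support of $\beta'_a$ is compact and lies in $V^\circ\times V^\circ$.

It remains to return from $\alpha'$ to $\alpha$. We have
$$\alpha_1\wedge\alpha_2=\alpha_1'\wedge\alpha'_2+d\nu,\qquad\text{where }\nu=h_1\alpha_2-h_2\alpha'_1 .$$
Since $X_1$ and $X_2$ commute, the functions $\beta_a=\beta'_a+\nu(X_a)$ satisfy the required equation. They have compact support in $V^\circ\times V^\circ$, because $h$, $\alpha(\xi)$ and $\alpha'(\xi)$ have compact support in $V^\circ$. This proves Proposition \ref{p:exact}.\qed

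\section{Flexibility of actions with an inert region}\label{s:surgery}

We now show that a manifold carrying a $k$-action can be simplified by surgery, provided there is a region in which the action ignores many directions.

\begin{definition}
Let $M$ carry a $k$-action. An \emph{inert region of width $p$} consists of:
\begin{itemize}
\item an open subset of $M$ identified with a product $L\times\R^p$, on which the action is the product of a $k$-action on $L$ with the trivial action on $\R^p$;
\item an invariant function $\chi\colon L\to[0,1]$ with compact support.
\end{itemize}
We denote by $L^\circ$ the interior of $\{\chi=1\}$. A continuous map $f$ from a finite complex to $L^\circ$ is \emph{framed} if $f^*TL$ is stably trivial.
\end{definition}

\begin{proposition}\label{p:surgery}
Let $k\ge1$, and let $A$ be a finite complex of Euler characteristic $1$, homotopy equivalent to a wedge of spheres of positive dimensions. There is an integer $c=c(k,A)$ with the following property. Let $W$ be a compact $(n+1)$-manifold built from handles of index at most $n-2$. Assume that:
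\begin{itemize}
\item $\partial W$ carries a $k$-action with finitely many disjoint inert regions $L_l\times\R^p$, where $p\ge c$ and $\dim L_l\ge c$;
\item there are framed maps $f_l\colon A\to L_l^\circ$ such that the space obtained from $W$ by attaching a cone along each $f_l$ is contractible.
\end{itemize}
Then $\Sp^n$ carries a $k$-action.
\end{proposition}

This follows from two lemmas. In both, attaching a \emph{toric cell} to a complex means attaching $\T^k\times\D^i$, with $i\ge2$, along an arbitrary map of $\T^k\times\Sp^{i-1}$.

\begin{lemma}\label{l:homotopy}
The complex $A$ of Proposition \ref{p:surgery} can be made contractible by attaching finitely many toric cells, one after the other.
\end{lemma}

\begin{lemma}[Toric surgery]\label{l:toric}
Let $W$ be a compact manifold whose boundary carries a $k$-action with an inert region $L\times\R^p$, where $p\ge2k$. Let $f\colon A\to L^\circ$ be a framed map from a finite complex. Let $A'$ be obtained from $A$ by attaching a toric cell $\T^k\times\D^i$, and assume $\dim L\ge2(k+i)+2$.

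Then one can modify the action inside the region, and attach a handle $\T^k\times\D^i\times\D^j$ there, so that the boundary of the resulting manifold $W'$ carries:
\begin{itemize}
\item a $k$-action, with an inert region $L'\times\R^{p-2k}$ contained in the union of the old region and the handle;
\item a framed map $f'\colon A'\to L'^\circ$, which restricts on $A$ to a map homotopic to $f$ and induces a homotopy equivalence $W\cup_fA'\to W'$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:surgery}]
Fix a sequence of toric cells given by Lemma \ref{l:homotopy}. If $c$ is large enough, Lemma \ref{l:toric} can be applied to each of them in turn, in each of the regions. The resulting manifold has the homotopy type of $W$ with a cone attached along each $f_l$, so it is contractible. It is still built from handles of index at most $n-2$, so its boundary is simply connected. By Smale's theorem, a compact contractible manifold of dimension at least $6$ with simply connected boundary is diffeomorphic to a disk \cite[\S9]{Mi1}. Its boundary $\Sp^n$ carries a $k$-action.
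\end{proof}

\begin{proof}[Proof of Lemma \ref{l:homotopy}]
We record a wedge of spheres by its reduced Poincar\'e polynomial $F(t)$. Put $\Pi=(1+t)^k$.

The quotient $(\T^k\times\Sp^{i-1})/(\T^k\times\mathrm{pt})$ is an iterated suspension of $\T^k$ with a disjoint base point. So it has the homotopy type of a wedge of spheres with polynomial $t^{i-1}\Pi$. Choose an attaching map which factors through this wedge, sends some of its spheres identically onto distinct spheres of our complex, and collapses the others. The result of the attachment is the reduced mapping cone, which is again a wedge of spheres. In particular, the following moves are available:
\begin{itemize}
\item \emph{creation}: $F\mapsto F+t^j\Pi$, for $j\ge2$;
\item \emph{shift}: $F\mapsto F-t^j+t^{j+1}(\Pi-1)$, if $t^j$ occurs in $F$;
\item \emph{cancellation}: $F\mapsto F-t^j\Pi$, if the result has nonnegative coefficients.
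\end{itemize}
They preserve the condition $F(-1)=0$, which holds initially.

First remove all circles by shifts. Then $F=t^2(1+t)E$ for some $E\in\Z[t]$. Adding to $E$ a large multiple of $(1+t)^{k-1}(1+t+\dots+t^{\deg E})$, we get a polynomial $E^+$ with nonnegative coefficients such that $F\equiv t^2(1+t)E^+$ modulo $\Pi$.

For each monomial $t^j$ of $t^2E^+$, counted with multiplicity, perform a creation and then a shift in degree $j$. Modulo $\Pi$, this subtracts $t^j(1+t)$ from $F$. We end with $F=t^2\Pi E'$ for some $E'\in\Z[t]$. Further creations make the coefficients of $E'$ nonnegative. Cancellations then reduce $F$ to zero.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:toric}]
Let $\Sigma=\T^k\times\Sp^{i-1}$. The composition of the attaching map with $f$ is homotopic in $L^\circ$ to an embedding, by general position. Fix a stable trivialization of $f^*TL$. The normal bundle of $\Sigma$ in $L$ is stably trivial, and its rank exceeds $\dim\Sigma+1$. It can therefore be trivialized in such a way that, together with the obvious parallelization of $\T^k\times\D^i$, it induces the given stable trivialization along $\Sigma$. This is the usual choice of framing in surgery (cf.\ \cite[\S1]{Wa}). We get a tubular neighbourhood $\Sigma\times\R^d\subset L^\circ$, on which $\T^k$ acts with generators $T_1,\dots,T_k$.\medskip

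\emph{Switching the action}. Write $\R^p=\C^k\times\R^{p-2k}$, with points $(z,w)$, and let $O_1,\dots,O_k$ generate the rotations of $\C^k$. Let $z_0=(1,\dots,1)$. Choose rotation invariant functions $\psi_1,\psi_2$, with values in $[0,1]$ and compact support in $(\C^*)^k\times\R^{p-2k}$, such that:
\begin{itemize}
\item $\psi_1=1$ near the support of $\psi_2$, and $\psi_2=1$ near $(z_0,0)$;
\item both are independent of $w$ for $w$ small.
\end{itemize}
Let $\chi_2$ be a compactly supported cut-off function of the coordinate in $\R^d$, equal to $1$ near $\Sigma$. Put $u_1=\chi\psi_1$ and $u_2=\chi_2\psi_2$. Replace the generators $X_\alpha$ of the action by
$$(1-u_1)X_\alpha+(u_1-u_2)O_\alpha+u_2T_\alpha .$$
Off the support of $u_2$, this is $(1-u_1)X_\alpha+u_1O_\alpha$. Near that support, it is $(1-u_2)O_\alpha+u_2T_\alpha$. In each case we interpolate between two commuting $k$-actions on different factors, using a function invariant under both. So we still have a $k$-action.\medskip

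\emph{The surgery}. Near $\Sigma\times\{(z_0,0)\}$ the new generators are the $T_\alpha$. Attach the handle along this submanifold, with the normal framing given by $\R^d\times\R^p$. The action extends to the new part $\T^k\times\D^i\times\Sp^{j-1}$ of the boundary by the rotations of $\T^k$.\medskip

\emph{The new region}. Let $L'$ be the result of the same surgery on the slice $L\times\C^k\times\{0\}$. It is an invariant submanifold of $\partial W'$. Away from the surgery, the coordinate $w$ gives it a product neighbourhood on which the action is independent of $w$. The normal framing $\partial_w$ extends over the new part of $L'$, where the action is that of $\T^k$. So we can extend this product neighbourhood $\T^k$-equivariantly, and we get $L'\times\R^{p-2k}$.

Let $\psi_0(z)$ be a rotation invariant cut-off function with compact support, equal to $1$ near the support of $\psi_1(\cdot,0)$. Let $\chi'=\chi\psi_0$, extended by $1$ over the new part of $L'$. This function is invariant, because the fields $T_\alpha$ occur only where it is locally equal to $1$.

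Finally, take $z_1\ne z_0$ close to $z_0$, and define $f'=(f,z_1)$ on $A$. On the toric cell, first follow the homotopy from the attaching map to $\Sigma$ inside $L^\circ\times\{z_1\}$. Then follow the cylinder $\Sigma\times[z_1,z_0)$, which after the surgery closes up to a parallel copy $\T^k\times\D^i\times\mathrm{pt}$ of the core of the handle. The map $f'$ is framed by our choice of normal trivialization. It induces the stated homotopy equivalence because $W'$ retracts by deformation onto the union of $W$ and this core.
\end{proof}

\section{Three commuting vector fields on spheres}\label{s:proof}

In this section we prove Theorems \ref{t:main} and \ref{t:higher}. Let $\SS_k$ be the set of integers $N$ such that $\Sp^{N-1}$ carries a $k$-action. Thus $\SS_1$ consists of the positive even integers.

\begin{lemma}\label{l:join}
The set $\SS_k$ is stable under addition.
\end{lemma}

\begin{proof}
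Let $(Z_\alpha)$ and $(Z'_\alpha)$ be $k$-actions on the unit spheres of $\R^N$ and $\R^{N'}$. Let $\mu$ be a function vanishing near $0$ and positive on $[1/2,1]$. Then the fields $\mu(|z|)Z_\alpha(z)+\mu(|z'|)Z'_\alpha(z')$ form a $k$-action on the unit sphere of $\R^N\times\R^{N'}$.
\end{proof}

The next statement is proved in the appendix.

\begin{proposition}\label{p:doubling}
Let $k\ge1$ and $N\in\SS_k$. Then $mN\in\SS_{k+1}$ for every large even integer $m$.
\end{proposition}

\begin{corollary}\label{c:doubling}
If $\SS_k$ contains all large multiples of $d$, then $\SS_{k+1}$ contains all large multiples of $2d$. In particular, $\SS_k$ contains all large multiples of $2^k$.
\end{corollary}

\begin{proof}
Choose $q$ such that $dq$ and $d(q+1)$ belong to $\SS_k$. If $l,l'$ are distinct large primes, then $2dql$ and $2d(q+1)l'$ belong to $\SS_{k+1}$, and their greatest common divisor is $2d$. Conclude with Lemma \ref{l:join}.
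\end{proof}

The substitute for $\D^4$ is provided by a Milnor fibre.

\begin{lemma}\label{l:four}
There is a compact parallelizable $4$-manifold $W_0$ of Euler characteristic $1$, homotopy equivalent to a wedge of spheres of positive dimensions, whose boundary $P$ is a principal circle bundle over $\T^2$.
\end{lemma}

\begin{proof}
The Milnor fibre of the singularity $x^2+y^3+z^6=0$ is parallelizable, and has the homotopy type of a wedge of $(2-1)(3-1)(6-1)=10$ two-spheres \cite[\S\S5, 6, 9]{Mi2}. Its boundary is the link $P$ of the singularity. The circle acts freely on $P$ with weights $(3,2,1)$. The quotient is the curve $x^2+y^3+1=0$ completed by one point, which is a torus.

Now take the boundary connected sum of the Milnor fibre with five copies of $\Sp^1\times\Sp^3$ minus an open ball. The boundary is unchanged and the manifold remains parallelizable. Its homotopy type acquires five circles and five $3$-spheres, so its Euler characteristic is $1$.
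\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Corollary \ref{c:doubling}, we can fix a multiple $N$ of $16$ and a $4$-action $(Z_0,Z_1,Z_2,Z_3)$ on $\Sp^{N-1}$.

Add an open collar to $W_0$. On the resulting manifold, choose a proper nonnegative function $\varphi$, with regular value $1$, such that $W_0=\{\varphi\le1\}$ and $P=\{\varphi=1\}$. Let $F\colon[0,\infty)\to[0,\infty)$ be a proper function, zero on $[0,3]$ and with positive derivative on $(3,\infty)$. For $m\ge2$, consider
$$W=\Big\{(w,z_1,\dots,z_m)\ :\ z_j\in\R^N,\quad\varphi(w)+\sum_jF(|z_j|)\le1\Big\}.$$
This is $W_0\times\D^{mN}$ with rounded corners, so it is built from handles of index at most $4$. Its boundary $M$ has dimension $n=mN+3$. The part of $M$ where all $|z_j|\le3$ is the product of $P$ with $m$ disks. This is the hole.

Let $(Y_1,Y_2,Y_3)$ be the action of Corollary \ref{c:filling}, in the variables $(w,z_1,z_2)$. Let $\kappa$ be equal to $1$ on $[0,1]$ and supported in $[0,3)$. Let $\mu$ be zero on $[0,1]$, positive on $(1,\infty)$ and equal to $1$ on $[3,\infty)$. Define vector fields on $M$ by
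$$X_\alpha=\Big(\prod_j\kappa(|z_j|)\Big)Y_\alpha+\sum_j\mu(|z_j|)\,Z_\alpha(z_j),\qquad\alpha=1,2,3 .$$
By Corollary \ref{c:filling}, the fields $Y_\alpha$ and $\mu(|z_j|)Z_\beta(z_j)$ all commute and preserve the functions $\kappa(|z_j|)$. So the $X_\alpha$ commute.

They are also independent. If $|z_j|>1$ for some $j$, the $z_j$-component of $X_\alpha$ is $\mu(|z_j|)Z_\alpha$ plus a multiple of $Z_0$, and these three vectors are independent. Otherwise $X_\alpha=Y_\alpha$.

Consider the open subset of $M$ where all $|z_j|>3$. The numbers $F(|z_j|)/(1-\varphi(w))$ are barycentric coordinates on an open simplex. They identify this subset with
$$L\times\R^{m-1},\qquad\text{where }L=\Int W_0\times(\Sp^{N-1})^m ,$$
and the action there involves only the spheres. Take a finite complex $A$ and a homotopy equivalence $A\to\Int W_0$. Take for $\chi$ a compactly supported function of $w$, equal to $1$ near the image of $A$. We get an inert region of width $m-1$. The map $A\to L^\circ$ which is constant on the sphere factors is framed, and it is a homotopy equivalence as a map to $W$.

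For $m$ large, Proposition \ref{p:surgery} therefore gives $mN+4\in\SS_3$. This number is congruent to $4$ modulo $8$, and $\SS_3$ contains all large multiples of $8$ by Corollary \ref{c:doubling}. By Lemma \ref{l:join}, $\SS_3$ contains all large multiples of $4$. The upper bound for $n\equiv3\pmod8$ is Adams' theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:higher}]
The case $v=2$ is Theorem \ref{t:main}. The general case follows by induction from Corollary \ref{c:doubling}.
\end{proof}

\section{Appendix: Joining holes in pairs}\label{s:appendix}

This appendix proves Proposition \ref{p:doubling}. We construct a $(k+1)$-action on a join of $m$ spheres outside $m$ holes, connect the holes in pairs by tunnels, and apply Proposition \ref{p:surgery}.

Let $(Z_1,\dots,Z_k)$ be a $k$-action on the unit sphere of $E=\R^N$. Note that $N$ is even. Let $m$ be even and large, and let $\Sp^n$ be the unit sphere of $E^m$. We write its points $(x_1,\dots,x_m)$ and put $r_j=|x_j|$.

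\subsection{An action with holes}

Fix $\eps>0$ with $100\,\eps\sqrt m<1$. Let $\mu$ be a function with values in $[0,1]$ which is zero on $[0,\eps]$, positive beyond, and equal to $1$ on $[2\eps,\infty)$. The fields $Z^j_\alpha=\mu(r_j)Z_\alpha(x_j)$ commute and preserve all the radii. Put
$$X_\alpha=\sum_jZ^j_\alpha\quad(1\le\alpha\le k),\qquad X_0=\sum_jj\,Z^j_1 .$$
The $x_j$-component of $\sum_{\alpha\ge0}c_\alpha X_\alpha$ is
$$\mu(r_j)\Big((jc_0+c_1)Z_1+\sum_{\alpha\ge2}c_\alpha Z_\alpha\Big).$$
So these $k+1$ fields are independent wherever at least two radii exceed $\eps$.

Let $\rho_j=(1-r_j^2)^{1/2}$. The sets $\{\rho_j\le1/2\}$ are disjoint. Each of them is the product of $\Sp^{N-1}$ with a disk, in the coordinates $x_j/r_j$ and $(x_i)_{i\ne j}$. On this disk, consider the field
$$\Delta_j=\sum_{i\ne j}(i-j)Z^i_1 ,$$
which is nonsingular for $\rho_j\ge1/4$. Let $\lambda$ be a function of $\rho_j$, zero for $\rho_j\le1/3$ and equal to $1$ near $1/2$. On $\{\rho_j\le1/2\}$, redefine
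$$X_\alpha=Z^j_\alpha+\lambda\sum_{i\ne j}Z_\alpha^i\quad(\alpha\ge1),\qquad X_0=\Delta_j+\lambda j\,X_1 .$$
These are the old fields where $\lambda=1$. They commute, and they are independent wherever $\Delta_j\ne0$. We thus have a $(k+1)$-action outside the holes $\{\rho_j<1/4\}$.

Near the boundary of the $j$-th hole, this action is the product of $(Z_\alpha)$ on $\Sp^{N-1}$ with the single field $\Delta_j$. In a thin shell around this boundary, we interpolate linearly between the coefficients $\mu(r_i)$ and $\mu(r_i/4\rho_j)$ in $\Delta_j$. This keeps $\Delta_j$ nonsingular and makes it invariant under dilations near $\rho_j=1/4$.

\subsection{The tunnels}

Let $j$ be odd and $j'=j+1$. Let $E'$ be the sum of the $m-2$ other copies of $E$. Let $S$ be the sphere of radius $1/4$ in $E\oplus E'$, with points $(y,x')$. Remove the holes $j$ and $j'$, and glue in the tunnel
$$\Sp^{N-1}\times S\times[0,1],\qquad\text{with points }(x,y,x',s).$$
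At $s=0$ we set $x_j/r_j=x$ and $x_{j'}=y$. At $s=1$ we set $x_{j'}/r_{j'}=x$ and $x_j=\iota(y)$, where $\iota\in\mathrm O(N)$ is chosen so that the result is orientable. The collars are matched by dilations.

Doing this for all odd $j$, we get the boundary $M$ of a manifold $W$, obtained from $\D^{n+1}$ by attaching $m/2$ copies of $\Sp^{N-1}\times\D^{n+1-N}\times[0,1]$. This manifold is built from handles of index at most $N$.

In the tunnel, let $X_\alpha=Z_\alpha(x)$ for $\alpha\ge1$. Regard $\Delta_j$ and $\Delta_{j'}$ as fields on $S$ through the two gluing maps. Let $\varsigma(s)\in[0,1]$ be equal to $0$ near $0$ and to $1$ near $1$, and put
$$X_0=(1-\varsigma)\Delta_j+\varsigma\Delta_{j'}+\varsigma(1-\varsigma)\Big(\prod_{i\ne j,j'}(1-\mu(r_i))\Big)\partial_s .$$
This field on $S\times[0,1]$ is nonsingular. Indeed, if $r_i>\eps$ for some $i\ne j,j'$, its $x_i$-component is nonzero, because $i-j$ and $i-j'$ have the same sign. Otherwise, either its $\partial_s$-component is nonzero or it is equal to $\Delta_j$ or $\Delta_{j'}$. So $M$ carries a $(k+1)$-action.

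\subsection{The inert regions}

For the pair $(j,j')$, let $\varpi=(r_i/|x'|)_{i\ne j,j'}$. This is a point of the unit sphere of $\R^{m-2}$. Consider the set of points of $M$ for which $\varpi$ lies in a small open disk around the diagonal point, and which:
\begin{itemize}
\item either lie outside all tunnels and satisfy $\min(r_j,r_{j'})<\eps$;
\item or lie in the tunnel of the pair and satisfy $|y|<\eps$.
\end{itemize}
On this set, $|x'|\ge1/5$. Hence $10\eps<r_i<1/2$ for all $i\ne j,j'$. In particular, the sets corresponding to different pairs are disjoint. Moreover $\mu(r_i)=1$ for these $i$, so the action preserves $\varpi$ and does not depend on it.

This set is therefore a product $L\times\R^{m-3}$ of the required kind, with $\dim L=n-m+3$. The functions $r_j$ and $r_{j'}$, and in the tunnel $|y|$ and $s$, are invariant on $L$. We take for $\chi$ a compactly supported function of these, equal to $1$ near the compact set where $r_jr_{j'}=0$ or $y=0$.

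Fix a unit vector $q\in E'$ with diagonal $\varpi$. The two disks
$$\{x_{j'}=0,\ x'\in\R_+q\}\quad\text{and}\quad\{x_j=0,\ x'\in\R_+q\},$$
truncated by the holes, meet only at their common centre $q$. The cylinder $\Sp^{N-1}\times\{(0,q/4)\}\times[0,1]$ joins their boundaries. The union of these three pieces is a copy, contained in $L^\circ$, of the complex
$$A=\Sp^N/(\text{two points})\simeq\Sp^1\vee\Sp^N .$$
This complex has Euler characteristic $1$, since $N$ is even.

The inclusion of $A$ in $L^\circ$ is framed. Over the circle, this holds because $M$ is orientable. Over the immersed sphere $\Sp^N$, the normal bundle in $M$ is $E\oplus q^\perp$ on each of the three pieces, and the gluing maps are constant. So this normal bundle is trivial, and $TM$ is stably trivial over the sphere.

Finally, collapsing $\D^{n+1}$ shows that $W$ has the homotopy type of a wedge of $m/2$ copies of $A$, and that our inclusions are homotopic to those of the summands. Attaching cones along them thus gives a contractible space. The complex $A$ does not depend on $m$, while $m-3$ and $\dim L$ tend to infinity with $m$. For $m$ large, Proposition \ref{p:surgery} gives a $(k+1)$-action on $\Sp^n=\Sp^{mN-1}$. This proves Proposition \ref{p:doubling}.\qed

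\end{document}
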